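# Exact Likelihood Inference in Probit, Tobit and Other Latent Gaussian Fields: Asymptotic Normality and Efficiency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dependent binary, censored and count data are routinely described as coarse or noisy readings of a correlated Gaussian vector. The likelihood of such a model is an integral whose dimension grows with the sample size. Much effort has gone into computing this integral, but for spatial and network data, and for non-Markov time series, the limit law of its maximizer has remained unknown. This article shows that it is normal. The starting point is that, under probit, tobit and multinomial probit observations, the latent field given the data is a unified skew-normal (SUN). This law has a uniformly concave log-density whose non-Gaussian part separates across sites, and the same holds for every log-concave response, including Poisson counts and stochastic volatility. From this structure we prove that the observed information concentrates uniformly over the parameter space. Local asymptotic normality follows. Under an identifiability condition that can be checked on pairs of sites, so do the efficiency of the maximum likelihood estimator, Wilks' theorem and the Bernstein–von Mises theorem. No stationarity, Markov property or spatial geometry is required. The main condition is that the covariance matrices and their derivatives be bounded on $\ell^p$ for some $p>2$, and an example shows that $p=2$ is not enough.

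*Keywords:* Bernstein–von Mises theorem, Local asymptotic normality, Spatial generalized linear mixed model, Spatial probit, Stochastic volatility, Unified skew-normal distribution.

## 1 Introduction

This article develops the large-sample theory of the exact likelihood for models in which a correlated Gaussian vector is seen through signs, censored values, choices or counts. These include spatial probit (McMillen, 1992; De Oliveira, 2000), model-based geostatistics (Diggle et al., 1998), censored and count time series (Zeger and Brookmeyer, 1986; Zeger, 1988) and stochastic volatility (Taylor, 1986). When the Gaussian vector itself is observed, asymptotic normality of the maximum likelihood estimator (MLE) under increasing-domain sampling is classical (Sweeting, 1980; Mardia and Marshall, 1984; Bachoc, 2014). When it is latent, the log-likelihood is no longer a sum of local terms, and each observation can influence the contribution of every other.

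This difficulty has directed the theory toward other estimators. Central limit theorems exist for estimators that ignore the dependence (Robinson, 1982; Poirier and Ruud, 1988; Davis et al., 2000) and for composite or partial likelihoods (Heagerty and Lele, 1998; Wang et al., 2013; Billé and Leorato, 2020), which are in general inefficient. For the exact MLE, the standard normality theorems require a hidden Markov chain with a finite state space or with transition densities bounded above and below (Bickel et al., 1998; Jensen and Petersen, 1999; Douc et al., 2004). This excludes Gaussian autoregressions. Consistency is known for general hidden Markov chains (Douc et al., 2011) and for partially observed Gibbs fields (Comets and Gidas, 1992), and crossed random effects have been treated by arguments specific to that design (Jiang, 2013, 2025). To our knowledge, asymptotic normality of the exact MLE has been open even for a probit or Poisson model driven by a planar field with exponential covariance.

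The idea used here comes from Bayesian computation. Extending Durante (2019), Anceschi et al. (2023) wrote probit, tobit and multinomial probit likelihoods in a single form. They showed that this form turns a Gaussian prior into a SUN posterior (Arellano-Valle and Azzalini, 2006), whose normalizing constant is the marginal likelihood. Results of this kind have served to compute predictions in dynamic and spatial models (Fasano et al., 2021; Cao et al., 2022). We take the whole latent field as the vector of coefficients. The likelihood of the unknown parameters is then a SUN normalizing constant, and its derivatives are SUN moments.

Section 2 defines a class of models that contains all those listed above. Section 3 gives the main results, namely concentration of the observed information, local asymptotic normality, and the limit laws of the MLE and of the posterior. Section 4 reduces identifiability to pairs of sites. Section 5 verifies the assumptions in standard models and shows that the main one cannot be weakened to a bound on eigenvalues. Section 6 discusses what remains open. Proofs are in the Supplementary Materials.

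Several tools are borrowed. Deriving normality from the stability of the observed information is the approach of Sweeting (1980). The covariance formula we use is due to Helffer and Sjöstrand (1994); see also Naddaf and Spencer (1997). Passing from $\ell^2$ to a slightly larger exponent goes back to Meyers (1963), and Armstrong and Wu (2022) combined such estimates with coupled Langevin dynamics to prove that the surface tension of a gradient interface is $C^2$. Whiteley (2021) used log-concavity to prove stability of filters.

## 2 A common form for the likelihood

At each of $n$ sites there is a latent vector $Z_i\in\mathbb R^m$. With $N=nm$, let

$$Z=(Z_1,\dots,Z_n)\sim \mathrm N_N(\mu(\theta),\Sigma(\theta)),\qquad \theta\in\Theta .$$

The set $\Theta\subset\mathbb R^q$ is compact and convex, and the true value $\theta_0$ lies in its interior. Given $Z$, the responses $Y_i$ are independent with known laws $\mathcal K_i(\cdot\mid Z_i)$. The integers $m$ and $q$ are fixed, while $\mu$, $\Sigma$ and $\mathcal K_i$ may depend on $n$.

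**Assumption 1.** For each $i$ there are a $\sigma$-finite measure $\varrho_i$ and a kernel $y\mapsto M_{i,y}$ such that $\mathcal K_i(\mathrm dy\mid z)\,\mathrm dz=M_{i,y}(\mathrm dz)\,\varrho_i(\mathrm dy)$. Each $M_{i,y}$ is nonzero and has a log-concave density on an affine subspace of $\mathbb R^m$, point masses being allowed.

Writing $\phi_N(\cdot\,;\Sigma)$ for the centered Gaussian density, the likelihood is

$$L_n(\theta)=\int \phi_N(z-\mu(\theta);\Sigma(\theta))\prod_{i=1}^n M_{i,Y_i}(\mathrm dz_i).\tag{1}$$

### 2.1 Probit, tobit and multinomial probit

For probit, $Y_i=\mathbb 1(Z_i>0)$ and $M_{i,y}$ is Lebesgue measure on a half-line. For multinomial or multivariate probit, it is Lebesgue measure on a polyhedral cone. For tobit, $Y_i=\max(Z_i,0)$, so $M_{i,y}$ is the point mass at $y$ if $y>0$ and Lebesgue measure on $(-\infty,0]$ if $y=0$. Exactly observed, rounded and missing values fit in the same way.

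### 2.2 Counts, volatility and other log-concave responses

If $Y_i$ has a density $g_i(y\mid z)$ that is log-concave in $z$, take $M_{i,y}(\mathrm dz)=g_i(y\mid z)\,\mathrm dz$. This covers logistic responses, the Poisson model $(Y_i\mid Z_i)\sim\mathrm{Poisson}(e^{Z_i})$, and the stochastic volatility model $(Y_i\mid Z_i)\sim \mathrm N(0,e^{Z_i})$. No smoothness or moment condition is placed on $g_i$.

### 2.3 The latent field

For $x\in\mathbb R^N$ let $\|x\|_s=(N^{-1}\sum_k|x_k|^s)^{1/s}$, and let $\|A\|_s$ be the induced operator norm.

**Assumption 2.** The maps $\mu$ and $\Sigma$ are $C^3$ on an open convex set $\Theta'\supset\Theta$. There are $p\in(2,\infty]$ and $\lambda,K>0$ such that, for all $n$, all $\theta\in\Theta'$ and all multi-indices with $0\le|\alpha|\le3$,

$$\Sigma(\theta)\succeq\lambda I,\qquad \|\partial^\alpha\Sigma(\theta)\|_p\le K,\qquad \|\partial^\alpha\mu(\theta)\|_p\le K .$$

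For $p=\infty$, this asks for bounded absolute row sums and bounded means. Any finite $p>2$ gives a weaker condition.

## 3 Likelihood asymptotics via unified skew-normals

Let $\ell_n=\log L_n$ and let $P_\theta$ be the law of $Y$. Expectations $\mathbb E$, variances and limits in probability refer to $\theta_0$. Define

$$S_n=n^{-1/2}\nabla\ell_n(\theta_0),\qquad \mathcal I_n=\mathrm{var}(S_n),\qquad \mathrm{KL}_n(\theta)=\mathrm{KL}(P_{\theta_0}\|P_\theta).$$

### 3.1 The conditional law of the latent field

Put $\tau^2=\lambda/2$, $\Gamma(\theta)=\Sigma(\theta)-\tau^2I$ and $\Omega(\theta)=\Gamma(\theta)^{-1}$. Then $Z=W+\tau\varepsilon$, where $W\sim\mathrm N_N(\mu,\Gamma)$ and $\varepsilon\sim \mathrm N_N(0,I)$ are independent. Given $W$, the responses are independent with densities

$$f_i(y\mid w_i)=\int\phi_m(z-w_i;\tau^2I)\,M_{i,y}(\mathrm dz)=:e^{-V_i(w_i;y)} .$$

Let $V(w;y)=\sum_iV_i(w_i;y_i)$ and $c_\theta(w)=\log\phi_N(w-\mu(\theta);\Gamma(\theta))$. The conditional law of $W$ given $Y=y$ is

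$$\nu_{\theta,y}(\mathrm dw)\propto e^{-U(w)}\,\mathrm dw,\qquad U(w)=-c_\theta(w)+V(w;y),\tag{2}$$

and its normalizing constant is $L_n(\theta)$.

For probit, $f_i(y\mid w_i)=\Phi((2y-1)w_i/\tau)$. More generally, for probit, tobit and multinomial probit, $e^{-V}$ is a Gaussian density times a Gaussian distribution function, both evaluated at affine functions of $w$. This is the likelihood of Anceschi et al. (2023) with $w$ in place of the regression coefficients, so their Theorem 1 shows that $\nu_{\theta,y}$ is a SUN. Lemma 1 records the properties of the SUN factors that we need and extends them to the whole class.

**Lemma 1.** *Under Assumption 1, each $V_i(\cdot\,;y)$ is smooth, $0\preceq\nabla^2V_i\preceq\tau^{-2}I$, and $\nabla^2V_i$ is Lipschitz with a constant depending only on $m$ and $\tau$. Moreover, $\nabla V_i(W_i;Y_i)=-\tau^{-1}\mathbb E(\varepsilon_i\mid W_i,Y_i)$.*

The bounds do not depend on $y$. Thus no pattern of responses, however atypical, can destroy the uniform convexity of $U$.

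Differentiating under the integral gives the identities of Louis (1982). With $\nu=\nu_{\theta,y}$ and $\partial_a=\partial/\partial\theta_a$,

$$\partial_a\ell_n=\mathbb E_\nu(\partial_ac_\theta),\qquad \partial_a\partial_b\ell_n=\mathbb E_\nu(\partial_a\partial_bc_\theta)+\mathrm{cov}_\nu(\partial_ac_\theta,\partial_bc_\theta).\tag{3}$$

The observed information therefore depends only on means and covariances of quadratic functions under (2).

### 3.2 Observed information and local asymptotic normality

**Theorem 1.** *Under Assumptions 1 and 2, there are $C,\gamma,\eta>0$, depending only on $m,q,p,\lambda,K,\Theta,\Theta'$, for which the following hold.*

*(a) For every $n$,*
$$\mathbb E\sup_{\theta\in\Theta}\big\|n^{-1}\nabla^2\ell_n(\theta)-n^{-1}\mathbb E\nabla^2\ell_n(\theta)\big\|\le Cn^{-\eta}.$$

*(b) The map $\theta\mapsto n^{-1}\mathbb E\nabla^2\ell_n(\theta)$ is bounded by $C$ and is $\gamma$-Hölder with constant $C$ on $\Theta$. It equals $-\mathcal I_n$ at $\theta_0$.*

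*(c) Uniformly for $h$ in bounded sets,*
$$\ell_n(\theta_0+h/\sqrt n)-\ell_n(\theta_0)=h^\top S_n-\tfrac12h^\top\mathcal I_nh+o_P(1).$$
*Moreover, $S_n$ converges in law to $\mathrm N_q(0,\mathcal I)$ along every subsequence on which $\mathcal I_n\to\mathcal I$.*

The proof has two main steps. First, $n^{-1}\nabla^2\ell_n$ is Hölder in $\theta$, uniformly in $n$. Second, no single response has much influence on the normalized score, which therefore concentrates. Finite differences then transfer this concentration to the Hessian. Both steps use $p>2$. The score is never approximated by a sum of local terms, which is why the sites need no geometry.

### 3.3 Maximum likelihood and the posterior distribution

**Assumption 3.** There is $c_0>0$ such that $\mathrm{KL}_n(\theta)\ge c_0n|\theta-\theta_0|^2$ for all $\theta\in\Theta$ and all large $n$.

By Theorem 1(b), this is equivalent to the two usual requirements: that $\mathcal I_n$ stay nonsingular in the limit, and that $n^{-1}\mathrm{KL}_n$ stay away from zero outside each neighborhood of $\theta_0$.

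**Theorem 2.** *Let Assumptions 1–3 hold, and let $\hat\theta_n$ be any measurable maximizer of $L_n$ over $\Theta$. Then $\mathcal I_n\succeq2c_0I$ for large $n$, and the following hold.*

*(a) $\sqrt n(\hat\theta_n-\theta_0)=\mathcal I_n^{-1}S_n+o_P(1)$, and $(n\mathcal I_n)^{1/2}(\hat\theta_n-\theta_0)\to\mathrm N_q(0,I)$ in law.*

*(b) $-n^{-1}\nabla^2\ell_n(\hat\theta_n)=\mathcal I_n+o_P(1)$, and $2\{\ell_n(\hat\theta_n)-\ell_n(\theta_0)\}\to\chi^2_q$ in law.*

*(c) If the prior density of $\theta$ is bounded, and is continuous and positive at $\theta_0$, then the total variation distance between the posterior and $\mathrm N_q(\hat\theta_n,(n\mathcal I_n)^{-1})$ tends to zero in probability.*

Together with Theorem 1(c), the expansion in (a) is the standard characterization of an asymptotically efficient estimator (van der Vaart, 1998, Chapter 8). In particular, no regular composite likelihood estimator has a smaller asymptotic variance. Part (b) justifies Wald and likelihood ratio regions, and part (c) gives frequentist validity to posterior credible ellipsoids.

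## 4 Identifiability from pairs of sites

Assumption 3 involves the intractable likelihood (1), but it can be checked on marginals. The next result is in the spirit of the subset argument of Jiang (2013). For a set $B$ of sites, let $\mathrm{KL}_B(\theta)$ be the divergence from the law of $(Y_i)_{i\in B}$ under $\theta_0$ to its law under $\theta$, in the same order as in $\mathrm{KL}_n$.

**Proposition 1.** *Under Assumptions 1 and 2, $\sum_{B\in\mathcal B}\mathrm{KL}_B(\theta)\le(K/\lambda)\,\mathrm{KL}_n(\theta)$ for every family $\mathcal B$ of disjoint sets of sites.*

Now let $m=1$. For tobit, Poisson and stochastic volatility responses, put $\zeta_{ij}=(\mu_i,\mu_j,\Sigma_{ii},\Sigma_{jj},\Sigma_{ij})$. For probit, where the scale is not identified, put

$$\zeta_{ij}=\big(\mu_i/\Sigma_{ii}^{1/2},\ \mu_j/\Sigma_{jj}^{1/2},\ \Sigma_{ij}/(\Sigma_{ii}\Sigma_{jj})^{1/2}\big).$$

**Corollary 1.** *Consider one of these four models under Assumption 2, with uniformly bounded means $\mu_i(\theta)$. Suppose there are graphs on the sites, with uniformly bounded degree and edge sets $E_n$, and a constant $c_1>0$, such that for all $\theta\in\Theta$ and all large $n$*

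$$\sum_{\{i,j\}\in E_n}|\zeta_{ij}(\theta)-\zeta_{ij}(\theta_0)|^2\ge c_1n|\theta-\theta_0|^2.\tag{4}$$

*Then Assumption 3 holds.*

Condition (4) involves only the means and covariances of the Gaussian field.

## 5 Illustrations

### 5.1 Geostatistical models

Let the sites $s_i\in\mathbb R^d$ be at least $d_0>0$ apart, and let each have another site within distance $d_1$. Take

$$\mu_i=x_i^\top\beta,\qquad \Sigma_{ij}=\sigma^2\exp(-|s_i-s_j|/\psi).$$

Suppose that the covariates are bounded and that $n^{-1}\sum_ix_ix_i^\top$ has eigenvalues bounded away from zero. Let $\Theta$ be a compact convex set of values $(\beta,\sigma^2,\psi)$ with $\sigma^2,\psi>0$. For probit, fix $\sigma^2=1$.

The separation of the sites and the exponential decay bound the absolute row sums of $\Sigma$ and of its derivatives. The smallest eigenvalue of $\Sigma$ is bounded below in terms of $d$, $d_0$ and the infimum of the spectral density on a fixed ball (Wendland, 2005, Theorem 12.3). Hence Assumption 2 holds.

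Join all pairs of sites within distance $d_1$. This graph has bounded degree and no isolated vertex. The map $(\sigma^2,\psi)\mapsto(\sigma^2,\sigma^2e^{-u/\psi})$ is bi-Lipschitz on compact sets, uniformly in $u\in[d_0,d_1]$, so (4) holds. Theorem 2 therefore applies, with no further condition, to probit, tobit, Poisson and stochastic volatility responses in every dimension $d$. Equally spaced sites with $d=1$ give the usual latent AR(1) models with positive autocorrelation.

### 5.2 Time series and networks

For a stationary latent series with constant mean, Assumption 2 holds if the mean has bounded derivatives, the spectral density is bounded below, and the autocovariances and their first three parameter derivatives are uniformly absolutely summable. The series need not be Markov.

For the network autoregression $Z=(I-\rho A)^{-1}(X\beta+e)$ with $e\sim\mathrm N_n(0,I)$ and bounded covariates, Assumption 2 holds if $A$ and $(I-\rho A)^{-1}$ have uniformly bounded absolute row and column sums. These are the conditions used for Gaussian responses by Lee (2004). In both cases Theorem 1 applies directly, and Theorem 2 applies under (4).

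### 5.3 Bounded eigenvalues do not suffice

Let $e_0,\dots,e_n$ be independent standard normals, and set

$$Z_i=\theta+e_i\quad(1\le i\le n),\qquad Z_0=e_0+n^{-1/2}\sum_{i=1}^ne_i .$$

Observe $Y_i=Z_i$ for $i\ge1$ and $Y_0=\mathbb 1(Z_0>0)$, with $\Theta=[-1,1]$ and $\theta_0=0$. The eigenvalues of $\Sigma$ are $1$ and $(3\pm\sqrt5)/2$, and $\mathrm{KL}_n(\theta)\ge n\theta^2/2$. Thus all assumptions hold, except that $p=2$.

Put $G=n^{-1/2}\sum_{i\ge1}Y_i$, $s=2Y_0-1$ and $h=\sqrt n\,\theta$. The likelihood is proportional to $\phi(G-h)\Phi(s(G-h))$. Under a uniform prior, the posterior of $s(G-h)$ therefore converges to the skew-normal density $2\phi(u)\Phi(u)$.

If $u_*>0$ is the mode of this density, then $\sqrt n\,\hat\theta_n=G-su_*$ with probability tending to one. This variable has density

$$\phi(x+u_*)\Phi(x+u_*)+\phi(x-u_*)\Phi(u_*-x).$$

The density is even, and its logarithm is $-x^2/2-u_*x+O(1)$ as $x\to+\infty$, so it is not normal. A single binary response thus invalidates Theorem 2(a) and (c) when $p=2$.

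## 6 Discussion and future research directions

The conjugacy that makes probit and tobit posteriors computable also controls their likelihood asymptotics. For log-concave responses and a short-range latent field, the exact likelihood behaves as it does in a regular model with independent observations.

Three settings are not covered. First, all unknown parameters belong to the Gaussian layer. Unknown ordinal thresholds or dispersion parameters would add non-quadratic terms to (3). Second, long memory, crossed random effects and infill sampling violate Assumption 2, and the rates may differ there. Third, the exponent $\eta$ in Theorem 1 is not optimized. Sharper rates would indicate how accurately (1) must be approximated for the resulting estimator to remain efficient.

## SUPPLEMENTARY MATERIALS

Constants $C$ and $C_k$ depend only on the quantities listed in Theorem 1, and on $k$. We write $|\cdot|$ for the Euclidean norm and $s'$ for the exponent conjugate to $s$. Since $m$ is fixed, norms computed from blocks and from coordinates are equivalent.

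For symmetric $A$ we have $\|A\|_s=\|A\|_{s'}$, and the Riesz–Thorin theorem gives

$$\|A\|_s\le\|A\|_2^{1-\vartheta}\|A\|_p^{\vartheta},\qquad 1/s=(1-\vartheta)/2+\vartheta/p .$$

Hence $\|A\|_2\le\|A\|_s\le\|A\|_p$ for $2\le s\le p$, and we may assume $p\le3$. In particular, $K^{-1}I\preceq\Omega\preceq\tau^{-2}I$.

We use the following inequality (Brascamp and Lieb, 1976, Theorem 5.1).

**(BL)** If $\xi$ has a density on an affine subspace that is proportional to $e^{-|x|^2/(2\sigma^2)}$ times a log-concave function, then $\mathbb E|u^\top(\xi-\mathbb E\xi)|^k\le\sigma^k\,\mathbb E|\mathrm N(0,1)|^k$ for all unit vectors $u$ and all $k\ge1$.

### S1 Proof of Lemma 1

The density of $M_{i,y}$ is bounded by the exponential of an affine function, so $f_i(y\mid w)$ is finite, positive and smooth in $w$. Let $\pi$ be the probability measure proportional to $\phi_m(z-w;\tau^2I)M_{i,y}(\mathrm dz)$. It is the law of $Z_i$ given $W_i=w$ and $Y_i=y$. Differentiation gives

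$$\nabla V_i=\tau^{-2}(w-\mathbb E_\pi Z_i),\qquad \nabla^2V_i=\tau^{-2}I-\tau^{-4}\mathrm{var}_\pi(Z_i),$$

and $\nabla^3V_i$ is $-\tau^{-6}$ times the third central moment tensor of $\pi$. The first formula is the last claim of the lemma. The other claims follow from (BL) with $\sigma=\tau$ and $k=2,3$. ∎

### S2 Estimates for the conditional law

Let $\mathcal H$ be the set of matrices $\Omega(\theta)+D$, where $\theta\in\Theta'$ and $D$ is symmetric and block-diagonal with $0\preceq D\preceq\tau^{-2}I$. By Lemma 1, $\mathcal H$ contains every Hessian of a potential $U$ in (2), and every average of such Hessians along a segment.

For a measurable path $H_t\in\mathcal H$, let $J_{u,t}$ solve $\partial_tJ_{u,t}=-H_tJ_{u,t}$ with $J_{u,u}=I$.

**Lemma S1.** *There are $r\in(2,3]$ and $c>0$, independent of $n$, such that for all $s\in[r',r]$:*

*(i) $\|\partial^\alpha\Omega\|_s\le C$ for $|\alpha|\le3$;*

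*(ii) $\|H\|_s\le C$ and $\|H^{-1}\|_s\le1/c$ for $H\in\mathcal H$;*

*(iii) $\|J_{u,t}\|_s\le e^{-c(t-u)}$ for $t\ge u$.*

*Proof.* The matrix $A=I-\Gamma/K$ satisfies $\|A\|_2\le1-\tau^2/K$ and $\|A\|_p\le3$. By Riesz–Thorin, there is $p_1\in(2,p]$, independent of $n$, with $\|A\|_{p_1}\le1-\tau^2/(2K)$. Hence $\Omega=K^{-1}\sum_{k\ge0}A^k$ is bounded on $\ell^{p_1}$. So are its derivatives, which are sums of products of $\Omega$ and derivatives of $\Sigma$.

Let $b=2\tau^{-2}$. For $H\in\mathcal H$ we have $\|I-H/b\|_2\le1-1/(Kb)$ and $\|I-H/b\|_{p_1}\le C$. A second application of Riesz–Thorin gives $r\in(2,p_1]$ and $c>0$ such that $\|bI-H\|_s\le b-c$ for $2\le s\le r$. By symmetry, this holds for $s\in[r',r]$.

The Neumann series now gives (ii). Grönwall's inequality applied to $e^{b(t-u)}J_{u,t}$ gives (iii). ∎

From now on, set

$$\gamma=r-2\in(0,1],\qquad T(y)=1+\|\nabla V(0;y)\|_r .$$

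**Lemma S2.** *For all $k\ge1$, $\theta\in\Theta'$ and $y$, a draw $\xi$ from $\nu=\nu_{\theta,y}$ satisfies $\mathbb E_\nu\|\xi\|_r^k\le C_kT(y)^k$. Moreover, $\mathbb E\,T(Y)^k\le C_k$.*

*Proof.* We may take $k\ge r$, so that $\|x\|_r\le\|x\|_k$. Let $\bar\xi=\mathbb E_\nu\xi$. Since $\nabla^2U\succeq K^{-1}I$, (BL) gives $\mathbb E_\nu\|\xi-\bar\xi\|_r^k\le C_k$.

Integration by parts gives $\mathbb E_\nu\nabla U(\xi)=0$. Hence, by Lemma S1,

$$\|\nabla U(\bar\xi)\|_r\le C\,\mathbb E_\nu\|\xi-\bar\xi\|_r\le C.$$

Next, $\nabla U(\bar\xi)-\nabla U(0)=H\bar\xi$ for some $H\in\mathcal H$, and $\nabla U(0)=-\Omega\mu+\nabla V(0;y)$. Therefore $\|\bar\xi\|_r\le CT(y)$, which proves the first claim.

By Lemma 1 and Jensen's inequality, every coordinate of $\nabla V(W;Y)$ has $k$th moment at most $C_k$. Also $\|\nabla V(0;Y)-\nabla V(W;Y)\|_r\le C\|W\|_r$ and $\mathbb E\|W\|_r^k\le C_k$. This proves the second claim. ∎

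The Langevin diffusion $\mathrm d\xi_t=-\nabla U(\xi_t)\,\mathrm dt+\sqrt2\,\mathrm dB_t$ is reversible with invariant law $\nu$. We write $\mathsf E$ for expectation over such diffusions, with the responses held fixed.

**Lemma S3.** *Let $U,\tilde U$ be two potentials of the form (2), with laws $\nu,\tilde\nu$. Fix $s\in[r',r]$ and $k\ge1$. Their stationary Langevin diffusions can be coupled so that $\Delta_t=\xi_t-\tilde\xi_t$ satisfies*

$$\sup_{t\ge0}\,(\mathsf E\|\Delta_t\|_s^k)^{1/k}\le\frac2c\,\big(\mathbb E_\nu\|\nabla\tilde U-\nabla U\|_s^k\big)^{1/k}.$$

*Proof.* If the right side is zero, take the two diffusions equal. Otherwise, start each from its invariant law and use the same Brownian motion. Then

$$\partial_t\Delta_t=-H_t\Delta_t+(\nabla\tilde U-\nabla U)(\xi_t),$$

where $H_t\in\mathcal H$ is the average of $\nabla^2\tilde U$ between $\tilde\xi_t$ and $\xi_t$. By Lemma S1,

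$$\|\Delta_t\|_s\le e^{-ct}\|\Delta_0\|_s+\int_0^te^{-c(t-u)}\|(\nabla\tilde U-\nabla U)(\xi_u)\|_s\,\mathrm du .$$

Apply Minkowski's inequality and stationarity. Then move the origin of time forward until the first term is smaller than the bound on the second. ∎

For a quadratic function $Q(w)=w^\top Aw+v^\top w+a$ with $A$ symmetric, define $[Q]=\|A\|_r+\|v\|_r+|a|/N$. If $[Q]\le1$, Hölder's inequality gives

$$\begin{aligned}
&\|\nabla Q(w)\|_r\le2(1+\|w\|_r),\qquad \|\nabla Q(w)-\nabla Q(\tilde w)\|_r\le2\|w-\tilde w\|_r,\\
&N^{-1}|Q(w)|\le(1+\|w\|_r)^2,\\
&N^{-1}|Q(w)-Q(\tilde w)|\le2(1+\|w\|_r+\|\tilde w\|_r)\,\|w-\tilde w\|_{r'} .
\end{aligned}\tag{S.1}$$

Lemma S1 and Assumption 2 imply

$$[\partial^\alpha c_\theta]\le C\qquad(1\le|\alpha|\le3).\tag{S.2}$$

Here the derivatives of $\log\det\Gamma$ are traces of matrices with bounded operator norm, so they are $O(N)$.

For quadratic $F$ and $G$, the Helffer–Sjöstrand formula reads

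$$\mathrm{cov}_\nu(F,G)=\int_0^\infty\mathsf E\big[\nabla G(\xi_t)^\top J_{0,t}\nabla F(\xi_0)\big]\,\mathrm dt,\tag{S.3}$$

where $\xi_t$ is stationary and $J$ is built from $H_t=\nabla^2U(\xi_t)$. Indeed, if $\mathcal P_t$ is the semigroup of the diffusion, then $\mathrm{cov}_\nu(F,G)=\int_0^\infty\mathbb E_\nu[\nabla F^\top\nabla\mathcal P_tG]\,\mathrm dt$, and $J_{0,t}$ is the Jacobian of $\xi_t$ with respect to $\xi_0$.

**Lemma S4.** *For all $y$ and all $\theta,\tilde\theta\in\Theta'$, with $T=T(y)$,*

$$n^{-1}\|\nabla^2\ell_n(\theta)\|\le CT^2,\qquad n^{-1}\|\nabla^2\ell_n(\theta)-\nabla^2\ell_n(\tilde\theta)\|\le CT^3|\theta-\tilde\theta|^\gamma .$$

*Proof.* By (S.1), (S.3) and Lemmas S1 and S2,

$$N^{-1}|\mathbb E_\nu F|\le C[F]T^2,\qquad N^{-1}|\mathrm{cov}_\nu(F,G)|\le C[F][G]T^2.\tag{S.4}$$

With (3) and (S.2), this proves the first bound. It also proves the second when $\delta:=|\theta-\tilde\theta|\ge1$.

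Let $\delta<1$, $\nu=\nu_{\theta,y}$ and $\tilde\nu=\nu_{\tilde\theta,y}$. By (S.2) and (S.4), replacing the derivatives of $c_{\tilde\theta}$ by those of $c_\theta$ in (3) costs at most $CN\delta T^2$. It remains to compare means and covariances under $\nu$ and $\tilde\nu$ of fixed quadratic functions with $[F],[G]\le1$.

Since $[c_\theta-c_{\tilde\theta}]\le C\delta$, we have $\|(\nabla\tilde U-\nabla U)(w)\|_r\le C\delta(1+\|w\|_r)$. Lemmas S2 and S3 provide a coupling with

$$\sup_{t\ge0}(\mathsf E\|\Delta_t\|_r^3)^{1/3}\le C\delta T.\tag{S.5}$$

By (S.1), the means of $F$ then differ by at most $CN\delta T^2$.

For the covariances, subtract the two versions of (S.3), and write $\tilde H_t$ and $\tilde J$ for the matrices of the second diffusion. The difference of the integrands is

$$\begin{aligned}
&\{\nabla G(\xi_t)-\nabla G(\tilde\xi_t)\}^\top J_{0,t}\nabla F(\xi_0)+\nabla G(\tilde\xi_t)^\top J_{0,t}\{\nabla F(\xi_0)-\nabla F(\tilde\xi_0)\}\\
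&\qquad+\nabla G(\tilde\xi_t)^\top(J_{0,t}-\tilde J_{0,t})\nabla F(\tilde\xi_0).
\end{aligned}$$

By (S.1) and (S.5), the first two terms have expected absolute value at most $CNe^{-ct}\delta T^2$. For the third, use

$$J_{0,t}-\tilde J_{0,t}=-\int_0^tJ_{u,t}(H_u-\tilde H_u)\tilde J_{0,u}\,\mathrm du .$$

The matrix $H_u-\tilde H_u$ is $\Omega(\theta)-\Omega(\tilde\theta)$ plus a block-diagonal matrix. By Lemma 1, the $i$th block has norm at most $C\min(1,|\Delta_{u,i}|)\le C|\Delta_{u,i}|^\gamma$. Since $\gamma/r+1/r+1/r=1$, Hölder's inequality gives, for all $v$ and $x$,

$$N^{-1}|v^\top(H_u-\tilde H_u)x|\le C(\delta+\|\Delta_u\|_r^\gamma)\,\|v\|_r\|x\|_r .$$

Take $v=J_{u,t}^\top\nabla G(\tilde\xi_t)$ and $x=\tilde J_{0,u}\nabla F(\tilde\xi_0)$, and note that $\|J_{u,t}^\top\|_r=\|J_{u,t}\|_{r'}$. By Lemma S1, the third term is bounded in absolute value by

$$CNe^{-ct}(1+\|\tilde\xi_t\|_r)(1+\|\tilde\xi_0\|_r)\int_0^t(\delta+\|\Delta_u\|_r^\gamma)\,\mathrm du .$$

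By Hölder's inequality, Lemma S2 and (S.5), its expectation is at most $CNte^{-ct}\delta^\gamma T^3$. Integrating over $t$ completes the proof. ∎

### S3 Concentration of the score

Let $Y^*$ be a conditionally independent copy of $Y$ given $W$. Let $Y^{(i)}$ be $Y$ with $Y_i$ replaced by $Y_i^*$.

**Lemma S5.** *For every square-integrable $F$,*

$$\mathrm{var}\,F(Y)\le\tfrac12(1+K\tau^{-2})\sum_{i=1}^n\mathbb E\{F(Y)-F(Y^{(i)})\}^2 .$$

*Proof.* By truncation, we may assume that $F$ is bounded. Put

$$v_i=\mathbb E\,\mathrm{var}(F\mid W,Y_{-i})=\tfrac12\mathbb E\{F(Y)-F(Y^{(i)})\}^2 .$$

The Efron–Stein inequality, applied given $W$, yields $\mathbb E\,\mathrm{var}(F\mid W)\le\sum_iv_i$.

The function $G(w)=\mathbb E(F\mid W=w)$ is a Gaussian convolution of a bounded function, and

$$\nabla_{w_i}G(w)=-\mathbb E\{F\,\nabla V_i(w_i;Y_i)\mid W=w\}.$$

By Lemma 1, given $W$ and $Y_{-i}$, the vector $\nabla V_i(W_i;Y_i)$ has mean zero and covariance at most $\tau^{-2}I$. The Cauchy–Schwarz inequality therefore gives $\mathbb E|\nabla_{w_i}G(W)|^2\le\tau^{-2}v_i$. Since $\Gamma\preceq KI$, the Gaussian Poincaré inequality gives $\mathrm{var}\,G(W)\le K\tau^{-2}\sum_iv_i$. Add the two bounds. ∎

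**Lemma S6.** *For every $\theta\in\Theta'$ and every $a$, $\ \mathrm{var}\{n^{-1}\partial_a\ell_n(\theta)\}\le Cn^{-\gamma/r}$.*

*Proof.* Let $F(y)=n^{-1}\mathbb E_{\nu_{\theta,y}}(\partial_ac_\theta)$. Put $u_i=\nabla V_i(0;Y_i)$, $u_i^*=\nabla V_i(0;Y_i^*)$ and $\bar T=T(Y)+T(Y^*)$. Then $T(Y^{(i)})\le\bar T$ for all $i$.

Let $U$ and $\tilde U$ be the potentials of $\nu=\nu_{\theta,Y}$ and $\nu_{\theta,Y^{(i)}}$. Their gradients differ only in block $i$. By Lemma 1,

$$\|(\nabla\tilde U-\nabla U)(w)\|_{r'}\le Cn^{-1/r'}(|u_i|+|u_i^*|+|w_i|).$$

Apply Lemma S3 with $s=r'$ and $k=2$. With (S.1), (S.2), Lemma S2 and the Cauchy–Schwarz inequality, this gives

$$\{F(Y)-F(Y^{(i)})\}^2\le C\bar T^2n^{-2/r'}\big(|u_i|^2+|u_i^*|^2+\mathbb E_\nu|\xi_i|^2\big).$$

The law $\nu$ does not depend on $i$, and $\|\cdot\|_2\le\|\cdot\|_r$. Hence the sum over $i$ is at most $C\bar T^4n^{1-2/r'}=C\bar T^4n^{-\gamma/r}$. Conclude with Lemmas S2 and S5. ∎

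### S4 Proofs of Theorems 1 and 2

**Proof of Theorem 1.** We begin with (b). Boundedness and Hölder continuity follow from Lemmas S2 and S4. At $\theta_0$, the measure $\nu_{\theta_0,Y}$ is the true conditional law of $W$. Therefore (3) gives $\mathbb ES_n=0$. With derivatives taken in $\theta$, it also gives

$$-\mathbb E\nabla^2\ell_n(\theta_0)=\mathrm{var}\{\nabla c_{\theta_0}(W)\}-\mathbb E\,\mathrm{var}\{\nabla c_{\theta_0}(W)\mid Y\}=n\mathcal I_n .$$

For (a), let $g_n=n^{-1}(\nabla\ell_n-\mathbb E\nabla\ell_n)$ and $R_n=n^{-1}(\nabla^2\ell_n-\mathbb E\nabla^2\ell_n)$. By Lemmas S2 and S4, $R_n$ is the Jacobian of $g_n$ and is $\gamma$-Hölder with constant $CT(Y)^3$.

Choose $\delta_0\in(0,1]$ such that the closed $\delta_0$-neighborhood of $\Theta$ lies in $\Theta'$. For $\delta\le\delta_0$, $\theta\in\Theta$ and a coordinate vector $e_a$,

$$|R_n(\theta)e_a|\le\delta^{-1}|g_n(\theta+\delta e_a)-g_n(\theta)|+CT(Y)^3\delta^\gamma .$$

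Apply this on a $\delta$-net of $\Theta$ with at most $C\delta^{-q}$ points, and extend to $\Theta$ by Hölder continuity. By Lemma S6,

$$\mathbb E\sup_\Theta\|R_n\|\le C\big(\delta^\gamma+\delta^{-q-1}n^{-\gamma/(2r)}\big).$$

Taking $\delta=\delta_0n^{-\gamma/\{2r(q+1+\gamma)\}}$ proves (a).

The expansion in (c) follows from Taylor's formula, (a) and (b). It remains to identify the limit of $S_n$. Fix $h$, and let $\theta_h=\theta_0+h/\sqrt n$ and $\Lambda_n=L_n(\theta_h)/L_n(\theta_0)$. Then $\mathbb E\Lambda_n=1$. By the data processing inequality,

$$\mathbb E(\Lambda_n\log\Lambda_n)=\mathrm{KL}(P_{\theta_h}\|P_{\theta_0})\le\mathbb E_{\theta_h}\{c_{\theta_h}(W)-c_{\theta_0}(W)\}\le C|h|^2 .$$

The last step is a Taylor expansion about $\theta_h$, using (S.1), (S.2) and the fact that the Gaussian score has mean zero. Hence $(\Lambda_n)$ is uniformly integrable.

The vectors $S_n$ are tight by (b). Suppose that $\mathcal I_n\to\mathcal I$ and $S_n\to S$ in law along a subsequence. Then $\Lambda_n\to\exp(h^\top S-h^\top\mathcal Ih/2)$ in law, and the limit has mean one by uniform integrability. Thus $\mathbb Ee^{h^\top S}=e^{h^\top\mathcal Ih/2}$ for every $h$, and $S\sim\mathrm N_q(0,\mathcal I)$. ∎

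**Proof of Theorem 2.** For $\theta=\theta_0+v\in\Theta$, Taylor's formula and $\mathbb ES_n=0$ give

$$\mathrm{KL}_n(\theta)=-\int_0^1(1-t)\,v^\top\mathbb E\nabla^2\ell_n(\theta_0+tv)\,v\,\mathrm dt,$$

$$\ell_n(\theta)-\ell_n(\theta_0)=\sqrt n\,v^\top S_n-\mathrm{KL}_n(\theta)+n\int_0^1(1-t)\,v^\top R_n(\theta_0+tv)\,v\,\mathrm dt .$$

Letting $v\to0$ in the first identity, Assumption 3 yields $\mathcal I_n\succeq2c_0I$.

By Theorem 1(a), the event $\{\sup_\Theta\|R_n\|\le c_0\}$ has probability tending to one. On this event, the second identity gives

$$\ell_n(\theta_0+h/\sqrt n)-\ell_n(\theta_0)\le h^\top S_n-\tfrac12c_0|h|^2\qquad\text{for all }h\in\sqrt n(\Theta-\theta_0).\tag{S.6}$$

Therefore $\hat h=\sqrt n(\hat\theta_n-\theta_0)$ satisfies $|\hat h|\le2|S_n|/c_0$ on this event, and is tight.

Compare the expansion of Theorem 1(c) at $\hat h$ and at $\mathcal I_n^{-1}S_n$. Since $\hat h$ is a maximizer and $\mathcal I_n\succeq2c_0I$, we obtain

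$$\hat h=\mathcal I_n^{-1}S_n+o_P(1),\qquad 2\{\ell_n(\hat\theta_n)-\ell_n(\theta_0)\}=S_n^\top\mathcal I_n^{-1}S_n+o_P(1).$$

Every subsequence has a further one along which $\mathcal I_n$ converges to a nonsingular limit. Hence $\mathcal I_n^{-1/2}S_n\to\mathrm N_q(0,I)$ in law. This proves (a) and the second claim in (b). The first claim in (b) follows from Theorem 1(a), Theorem 1(b) and the consistency of $\hat\theta_n$.

For (c), let $\pi$ be the prior density, extended by zero outside $\Theta$. The posterior density of $h$ is proportional to

$$\pi(\theta_0+h/\sqrt n)\exp\{\ell_n(\theta_0+h/\sqrt n)-\ell_n(\theta_0)\}.$$

On bounded sets, this differs from $\pi(\theta_0)\exp(h^\top S_n-h^\top\mathcal I_nh/2)$ by $o_P(1)$ uniformly. By (S.6), with probability tending to one, both functions are at most $(\sup\pi)\exp(h^\top S_n-c_0|h|^2/2)$ everywhere. Since $S_n$ is tight, their $L^1$ distance is $o_P(1)$.

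The integral of the second function is bounded away from zero, because $\mathcal I_n$ is bounded. Thus the posterior of $h$ is within $o_P(1)$ of $\mathrm N_q(\mathcal I_n^{-1}S_n,\mathcal I_n^{-1})$ in total variation. By (a), the center may be replaced by $\hat h$. ∎

### S5 Proofs of Proposition 1 and Corollary 1

**Proof of Proposition 1.** We use Theorem 1 of Chen et al. (2015). It states that if jointly Gaussian vectors $Z_B$, $B\in\mathcal B$, have a covariance matrix at most $\kappa$ times its block-diagonal part, then

$$\mathbb E\prod_BG_B(Z_B)\le\prod_B\{\mathbb E\,G_B(Z_B)^\kappa\}^{1/\kappa}$$

for all nonnegative measurable $G_B$. By Assumption 2, this applies under $\theta$ with $\kappa=K/\lambda\ge1$.

Let $F_B$ be the $1/\kappa$ power of the ratio of the densities of $Y_B$ under $\theta_0$ and under $\theta$. Take $G_B(Z_B)=\mathbb E(F_B\mid Z_B)$. By Jensen's inequality, $\mathbb E_\theta G_B^\kappa\le\mathbb E_\theta F_B^\kappa=1$. Conditional independence then gives $\mathbb E_\theta\prod_BF_B\le1$. The variational formula for relative entropy yields

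$$\mathrm{KL}_n(\theta)\ge\mathbb E\sum_B\log F_B-\log\mathbb E_\theta\prod_BF_B\ge\kappa^{-1}\sum_B\mathrm{KL}_B(\theta).\qquad∎$$

**Proof of Corollary 1.** A graph of maximum degree $D$ is a union of at most $2D-1$ matchings. By Proposition 1 and (4), it suffices to show that

$$\mathrm{KL}_{\{i,j\}}(\theta)\ge c_2|\zeta_{ij}(\theta)-\zeta_{ij}(\theta_0)|^2$$

for a constant $c_2>0$. The vectors $\zeta_{ij}$ stay in a compact set on which the $2\times2$ covariance or correlation matrix is nonsingular.

For each model we give a statistic $t(Y_i,Y_j)$ with bounded second moments, whose mean is a smooth injective function of $\zeta_{ij}$ with invertible Jacobian.

- *Probit.* Take $t=(Y_i,Y_j,Y_iY_j)$. The first two means determine the standardized latent means. The derivative of the third in the correlation is a bivariate normal density, which is positive.
- *Tobit.* Take the indicators of $Y_i>0$, $Y_i>1$, $Y_j>0$, $Y_j>1$ and $\min(Y_i,Y_j)>0$. The first four means determine $\mu_i,\Sigma_{ii},\mu_j,\Sigma_{jj}$. The last is handled as for probit.
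- *Poisson.* Take $t=(Y_i,\,Y_i(Y_i-1),\,Y_j,\,Y_j(Y_j-1),\,Y_iY_j)$. The logarithms of the means form an invertible linear function of $\zeta_{ij}$.
- *Stochastic volatility.* Take $t=(Y_i^2,\,Y_i^4/3,\,Y_j^2,\,Y_j^4/3,\,Y_i^2Y_j^2)$, which has the same means as in the Poisson case.

Such a map has a Lipschitz inverse on the image of a compact set. Finally, the Cauchy–Schwarz inequality and the bound of squared Hellinger distance by relative entropy give

$$|\mathbb E_\theta t-\mathbb E_{\theta_0}t|^2\le2(\mathbb E_\theta|t|^2+\mathbb E_{\theta_0}|t|^2)\,\mathrm{KL}_{\{i,j\}}(\theta).\qquad∎$$

## References

Anceschi, N., Fasano, A., Durante, D. and Zanella, G. (2023). Bayesian conjugacy in probit, tobit, multinomial probit and extensions: a review and new results. *J. Amer. Statist. Assoc.* arXiv:2206.08118.

Arellano-Valle, R. B. and Azzalini, A. (2006). On the unification of families of skew-normal distributions. *Scand. J. Statist.*

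Armstrong, S. and Wu, W. (2022). $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. *Comm. Pure Appl. Math.*

Bachoc, F. (2014). Asymptotic analysis of the role of spatial sampling for covariance parameter estimation of Gaussian processes. *J. Multivariate Anal.*

Bickel, P. J., Ritov, Y. and Rydén, T. (1998). Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. *Ann. Statist.*

Billé, A. G. and Leorato, S. (2020). Partial ML estimation for spatial autoregressive nonlinear probit models with autoregressive disturbances. *Econometric Rev.*

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.*

Cao, J., Durante, D. and Genton, M. G. (2022). Scalable computation of predictive probabilities in probit models with Gaussian process priors. *J. Comput. Graph. Statist.*

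Chen, W.-K., Dafnis, N. and Paouris, G. (2015). Improved Hölder and reverse Hölder inequalities for Gaussian random vectors. *Adv. Math.*

Comets, F. and Gidas, B. (1992). Parameter estimation for Gibbs distributions from partially observed data. *Ann. Appl. Probab.*

Davis, R. A., Dunsmuir, W. T. M. and Wang, Y. (2000). On autocorrelation in a Poisson regression model. *Biometrika.*

De Oliveira, V. (2000). Bayesian prediction of clipped Gaussian random fields. *Comput. Statist. Data Anal.*

Diggle, P. J., Tawn, J. A. and Moyeed, R. A. (1998). Model-based geostatistics. *J. R. Stat. Soc. C.*

Douc, R., Moulines, E., Olsson, J. and van Handel, R. (2011). Consistency of the maximum likelihood estimator for general hidden Markov models. *Ann. Statist.*

Douc, R., Moulines, E. and Rydén, T. (2004). Asymptotic properties of the maximum likelihood estimator in autoregressive models with Markov regime. *Ann. Statist.*

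Durante, D. (2019). Conjugate Bayes for probit regression via unified skew-normal distributions. *Biometrika.*

Fasano, A., Rebaudo, G., Durante, D. and Petrone, S. (2021). A closed-form filter for binary time series. *Stat. Comput.*

Heagerty, P. J. and Lele, S. R. (1998). A composite likelihood approach to binary spatial data. *J. Amer. Statist. Assoc.*

Helffer, B. and Sjöstrand, J. (1994). On the correlation for Kac-like models in the convex case. *J. Stat. Phys.*

Jensen, J. L. and Petersen, N. V. (1999). Asymptotic normality of the maximum likelihood estimator in state space models. *Ann. Statist.*

Jiang, J. (2013). The subset argument and consistency of MLE in GLMM: answer to an open problem and beyond. *Ann. Statist.*

Jiang, J. (2025). Asymptotic distribution of maximum likelihood estimator in generalized linear mixed models with crossed random effects. *Ann. Statist.*

Lee, L.-F. (2004). Asymptotic distributions of quasi-maximum likelihood estimators for spatial autoregressive models. *Econometrica.*

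Louis, T. A. (1982). Finding the observed information matrix when using the EM algorithm. *J. R. Stat. Soc. B.*

Mardia, K. V. and Marshall, R. J. (1984). Maximum likelihood estimation of models for residual covariance in spatial regression. *Biometrika.*

McMillen, D. P. (1992). Probit with spatial autocorrelation. *J. Regional Sci.*

Meyers, N. G. (1963). An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. *Ann. Scuola Norm. Sup. Pisa.*

Naddaf, A. and Spencer, T. (1997). On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.*

Poirier, D. J. and Ruud, P. A. (1988). Probit with dependent observations. *Rev. Econom. Stud.*

Robinson, P. M. (1982). On the asymptotic properties of estimators of models containing limited dependent variables. *Econometrica.*

Sweeting, T. J. (1980). Uniform asymptotic normality of the maximum likelihood estimator. *Ann. Statist.*

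Taylor, S. J. (1986). *Modelling Financial Time Series.* Wiley.

van der Vaart, A. W. (1998). *Asymptotic Statistics.* Cambridge University Press.

Wang, H., Iglesias, E. M. and Wooldridge, J. M. (2013). Partial maximum likelihood estimation of spatial probit models. *J. Econometrics.*

Wendland, H. (2005). *Scattered Data Approximation.* Cambridge University Press.

Whiteley, N. (2021). Dimension-free Wasserstein contraction of nonlinear filters. *Stochastic Process. Appl.*

Zeger, S. L. (1988). A regression model for time series of counts. *Biometrika.*

Zeger, S. L. and Brookmeyer, R. (1986). Regression analysis with censored autocorrelated data. *J. Amer. Statist. Assoc.*
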